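\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Overtaking and leapfrogging of concentrated vortex rings]{Concentrated vortex rings: overtakings, leapfrogging, and optimal time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Incompressible Euler flow, vortex rings, leapfrogging.}
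\subjclass{76B47, 35Q31, 37N10.}

\begin{document}

\begin{abstract}
We consider an ideal incompressible fluid, axisymmetric without swirl, whose vorticity is initially carried by $N$ rings of thickness $\eps$, circulation of order $|\log\eps|^{-1}$, and arbitrary profile. Butt\`a, Cavallaro, and Marchioro proved that, if the radii are distinct, then in the limit $\eps\to0$ each ring translates with constant speed on bounded time intervals. We remove the assumption on the radii: the conclusion holds through any overtaking, up to the first head-on collision of two rings of opposite sign. If there is no head-on collision, it holds for times $o(|\log\eps|)$ when the speeds are distinct, and for times $o(|\log\eps|^{1/2})$ in general. Both time scales are optimal. The same method proves the leapfrogging conjecture of Donati, Hientzsch, Lacave, and Miot on every bounded time interval.
\end{abstract}

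\maketitle

\section{Introduction and main results}
\label{sec:1}

This paper deals with the motion of $N$ coaxial vortex rings in an ideal incompressible fluid filling $\bb R^3$, in the limit of vanishing thickness $\eps$, when no particular profile is prescribed for the vorticity. A ring alone translates with constant speed. This was proved in \cite{BCM00} and recently extended to all times in \cite{GJZ}. For $N$ rings the same motion was obtained in \cite{BuM2} for short times, and in \cite{BCM22} on any bounded time interval, provided that the radii are distinct. In \cite{DHLM} the radii may differ by as little as $|\log\eps|^{-1/2}$, which is the regime of leapfrogging, but the result covers only a fraction of a period. The works on several rings all rely on showing that different rings keep disjoint supports. Here we allow the supports to mix, and we determine the time scales on which the rings translate freely.

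Let $x=(x_1,x_2)=(z,r)$ be the axial and radial coordinates, ranging in the half-plane $\Pi=\{x_2>0\}$. We denote by $e_1,e_2$ the coordinate vectors and set $x^\perp=(x_2,-x_1)$. For an axisymmetric flow without swirl the vorticity has only the angular component $\omega_\eps$, and the Euler equations read
\begin{equation}
\label{euler}
(\partial_t+u_\eps\cdot\nabla)\frac{\omega_\eps}{x_2}=0\,,\qquad u_\eps(x,t)=\int\!\rmd y\,H(x,y)\,\omega_\eps(y,t)\,,
\end{equation}
where $H(x,y)=x_2^{-1}\nabla_x^\perp S(x,y)$ and
\[
S(x,y)=\frac{\sqrt{x_2y_2}}{2\pi}\,F\Big(\frac{|x-y|^2}{x_2y_2}\Big)\,,\qquad F(s)=\int_0^\pi\!\rmd\theta\,\frac{\cos\theta}{\sqrt{s+2(1-\cos\theta)}}\,.
\]
A bounded initial vorticity with compact support in $\Pi$ gives rise to a unique global weak solution, see \cite{UY,MaP94}. Its velocity is continuous and generates a flow of homeomorphisms of $\Pi$ which preserves $x_2\,\rmd x$ and transports the measure $\omega_\eps\,\rmd x$. In particular the support stays compact in $\Pi$, and $t\mapsto\omega_\eps(\cdot,t)$ is continuous in $L^1$.

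Throughout the paper $\ell=|\log\eps|$, and $\Sigma(\zeta|\rho)$ is the open disk of center $\zeta$ and radius $\rho$. We take the initial data of \cite{BCM22}, without any condition on the radii. Given distinct points $\zeta^i=(z_i,r_i)\in\Pi$, intensities $a_i\ne0$, and $M>0$, we let $\omega_\eps(\cdot,0)=\sum_{i=1}^N\omega_{i,\eps}(\cdot,0)$, where each $\omega_{i,\eps}(\cdot,0)$ has a definite sign and
\begin{equation}
\label{data}
\supp\omega_{i,\eps}(\cdot,0)\subset\Sigma(\zeta^i|\eps)\,,\qquad \ell\int\!\rmd x\,\omega_{i,\eps}(x,0)=a_i\,,\qquad |\omega_{i,\eps}(\cdot,0)|\le\frac{M}{\eps^2\ell}\,.
\end{equation}
Transporting each term by the flow defines $\omega_{i,\eps}(\cdot,t)$. We measure how far the $i$-th ring has spread from a point $q$ by
\[
\mc M_i(q,R,t)=\ell\int_{|x-q|\ge R\eps}\!\rmd x\,|\omega_{i,\eps}(x,t)|\,.
\]
The expected motion is the free translation
\[
\zeta^i(t)=\zeta^i+v_i\,t\,e_1\,,\qquad v_i=\frac{a_i}{4\pi r_i}\,.
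\]
If $\zeta^i(t)=\zeta^k(t)$ for some $t>0$ and $i\neq k$, we speak of an \emph{overtaking} when $a_ia_k>0$, and of a \emph{head-on collision} when $a_ia_k<0$. We denote by $T_*\in(0,\infty]$ the time of the first head-on collision. Our main result is the following.

\begin{theorem}
\label{thm:1}
Assume Eq.~\eqref{data}, and let $T_\eps$ and $W(t)$ be as in one of these cases:
\begin{itemize}
\item[(1)] $T_\eps=T$ is any fixed time smaller than $T_*$, and $W(t)=1$;
\item[(2)] $T_*=\infty$, the speeds $v_i$ are distinct, $T_\eps=c_0\ell$, and $W(t)=1$;
\item[(3)] $T_*=\infty$, $T_\eps=c_0\sqrt\ell$, and $W(t)=1+t$.
\end{itemize}
Set $\Theta_\eps=\log\ell$ if an overtaking occurs in $[0,T_\eps]$, and $\Theta_\eps=1$ otherwise. There are $c_0,C>0$, depending only on $\{a_i\}$, $\{\zeta^i\}$, $M$ (and on $T$ in case {\rm(1)}), with the following property. For $\eps$ small enough and $t\in[0,T_\eps]$ there are points $q_1(t),\dots,q_N(t)$ such that
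\begin{gather}
\label{main1}
\mc M_i(q_i(t),R,t)\le C\Big(\frac{W(t)}{\log R}+\frac{\Theta_\eps}{\ell}\Big)\qquad\forall\,R\in[2,\eps^{-1/2}]\,,\\
\label{main2}
|q_i(t)-\zeta^i(t)|\le C\,\frac{(1+t)W(t)+\Theta_\eps}{\ell}\,.
\end{gather}
\end{theorem}

Choosing $R=\eps^{-1/2}$, we obtain the conclusion of \cite[Theorem 1.1]{BCM22} uniformly for $t\le T<T_*$, for $t=o(\ell)$, and for $t=o(\sqrt\ell)$, respectively. The same choice shows that $q_i(t)$ is determined up to $2\sqrt\eps$. None of the three ranges can be enlarged in general.

\begin{proposition}
\label{prop:sharp}
There are initial data satisfying Eq.~\eqref{data} for each of the following statements.
\begin{itemize}
\item[(a)] $T_*<\infty$, and the conclusion of case {\rm(1)} is false for every $T>T_*$.
\item[(b)] Case {\rm(2)} applies, and $|q_1(t)-\zeta^1(t)|\ge t/\ell$ for $1\le t\le c\,\ell$, with $c>0$.
\item[(c)] Case {\rm(3)} applies, the radii are distinct, and for every small $\vartheta>0$ the distance $|q_1(t)-\zeta^1(t)|$ at $t=\vartheta\sqrt\ell$ stays away from zero as $\eps\to0$.
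\end{itemize}
\end{proposition}

Our second theorem concerns rings of equal intensity $a$ placed at distances of order $\ell^{-1/2}$ from a point $\zeta^*=(z_*,r_*)\in\Pi$. Their relative motion is expected to be given by
\begin{equation}
\label{leap}
\dot Y_i=a\sum_{k\ne i}K(Y_i-Y_k)-\frac{a}{4\pi r_*^2}\,Y_{i,2}\,e_1\,,\qquad K(x)=-\frac{x^\perp}{2\pi|x|^2}\,.
\end{equation}

\begin{theorem}
\label{thm:2}
Let $Y(t)$ solve Eq.~\eqref{leap} with distinct $Y_1(0),\dots,Y_N(0)\in\bb R^2$, and assume Eq.~\eqref{data} with $a_i=a$ and $\zeta^i=\zeta^*+\ell^{-1/2}Y_i(0)$. For any $T>0$ there is $C>0$ such that, for $\eps$ small enough and $t\in[0,T]$, there are points $q_i(t)$ with
\[
\mc M_i(q_i(t),R,t)\le\frac{C}{\log R}+\frac{C}{\sqrt\ell}\,,\qquad\Big|q_i(t)-\zeta^*-\frac{a\,t}{4\pi r_*}\,e_1-\frac{Y_i(t)}{\sqrt\ell}\Big|\le\frac{C\log\ell}{\ell}
\]
for all $R\in[2,\eps^{-1/2}]$. Moreover, the integral of $\ell|\omega_\eps(\cdot,t)|$ outside the union of the disks $\Sigma(q_i(t)|\sqrt\eps)$ is at most $C/\ell$.
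\end{theorem}

\begin{remark}
Theorem \ref{thm:2} establishes \cite[Conjecture 1]{DHLM} on every bounded time interval. In \cite{DHLM} it is proved for small $T$ and distinct $Y_{i,2}(0)$, together with the separation of the supports, which we do not claim. For $N=2$ the difference $Y_1-Y_2$ is periodic, so the rings pass through each other any prescribed number of times. In this regime repeated passages were known for specially constructed solutions \cite{DDMW,GHH} and for the Gross--Pitaevskii equation \cite{JS}. For general data they were obtained in \cite{BCM25} in a different regime, with radii of order $\ell$.
\end{remark}

\begin{remark}
An extension to equal radii, up to the first collision of any kind, is announced in \cite[Remark 1.1]{BCM22}, although the proof given there keeps the rings apart only through their radii. Theorem \ref{thm:1} provides this extension and goes past the overtakings, even when several rings meet at the same point. When two rings meet, they avoid each other by a radial excursion of size $\log\ell/\ell$, see Eq.~\eqref{radial}. This accounts for the term $\Theta_\eps$ in Eq.~\eqref{main2}.
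\end{remark}

\begin{remark}
Three questions remain open. First, beyond times of order $\ell$ one may still hope for convergence of the mean speeds. This is true for $N=1$ by \cite{GJZ}, but we do not prove it for $N\ge2$. Our estimates need the vorticity to stay away from the axis and from vorticity of the opposite sign, and we can ensure this only up to times of order $\ell$. Second, for the latter reason we do not treat head-on collisions with $a_i+a_k\ne0$. Third, we do not decide whether a ring actually leaves vorticity behind.
\end{remark}

We now describe the strategy. As in \cite{Tur,BCM00}, and in the sharper forms of \cite{BCM25,DHLM,GJZ}, concentration is deduced from the energy: a ring whose energy is almost maximal keeps all its mass, except a fraction $O(1/\ell)$, in a small core. The remainder, which we call the tail, may run into another ring. We must then show that the cores do not exchange energy through the tails. The small mass of the tail does not control the energy flux across a given curve, because a small clump on the curve can induce velocities as large as a negative power of $\eps$.

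The main new idea is to let the solution select the curve. We choose a level set of a given function by maximizing a penalized functional of the vorticity. Maximality forces the vorticity to be sparse near this \emph{cut} at every scale, which bounds the energy flux. It also implies that fluid particles cross the cut in one direction only. Circular cuts around the cores give the result for bounded times, and straight cuts behind the cores give it for long times. Cuts around the paths of the rings replace the iterative confinement scheme of \cite{MaP94,BCM22}. The monotonicity of the selected level is an argument in the style of \cite{Top}. The use of almost monotone quantities in front of a moving line goes back to \cite{MMT} for solitons, and was developed in \cite{AJY} for Lamb dipoles.

The paper is organized as follows. In Section \ref{sec:2} we reduce Theorems \ref{thm:1} and \ref{thm:2} to a comparison with a system of circular filaments and to a statement on long times. Section \ref{sec:3} contains estimates at a fixed time, and the cuts are constructed in Section \ref{sec:4}. Bounded and long times are treated in Sections \ref{sec:5} and \ref{sec:6}. Appendix \ref{app:a} analyzes the overtakings of the filaments, and Appendix \ref{app:b} proves Proposition \ref{prop:sharp}.

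\section{Reduction to a system of circular filaments}
\label{sec:2}

We set $\omega=\ell\omega_\eps$, $\omega_i=\ell\omega_{i,\eps}$, $u[\mu]=\int\!\rmd y\,H(\cdot,y)\mu(y)$, and $u=u[\omega]$. The fluid particles then solve $\dot x=\ell^{-1}u(x,t)$, and for $f$ of class $C^1$,
\begin{equation}
\label{weak}
\frac{\rmd}{\rmd t}\int f\,\omega_i=\int\big(\partial_tf+\ell^{-1}u\cdot\nabla f\big)\,\omega_i\,.
\end{equation}
We omit the integration variables when no confusion can arise, and call $\|\mu\|=\int|\mu|$ the mass of $\mu$. The map $\omega(x_1,x_2,t)\mapsto-\omega(-x_1,x_2,t)$ sends solutions to solutions and reverses the intensities. Hence each statement on positive rings has a mirror image for negative ones, which we use without further mention.

We divide the indices into \emph{families} $J$, such that the intensities in a family have the same sign. We write $J(i)$ for the family of $i$ and $\omega_J=\sum_{i\in J}\omega_i$. To each family we attach a closed set $\mc T_J\subset\Pi$, its \emph{track}, independent of $\eps$ and bounded in the radial direction. We assume that, for some $\eta\in(0,1]$, the tracks are at distance at least $3\eta$ from each other and from the axis, and that $\dist(\zeta^i,\mc T_{J(i)})\le\eta/10$. We fix a strip $\mc S=\{r_-\le x_2\le r_+\}$, with $r_->0$, which contains the $2\eta$-neighborhoods of the tracks.

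\smallskip\noindent
\textit{On the constants.} The letters $C,c$, and the constants implicit in $O(\cdot)$, may depend on the fixed data: intensities, $M$, tracks, $\eta$, and fixed times. They never depend on $\eps$, nor on the parameter $D$ introduced below. We always take $\eps$ small enough.
\smallskip

We have $F>0$ and $F'<0$, as one sees by pairing $\theta$ with $\pi-\theta$. By \cite[Section 2]{FS},
\[
F(s)=-\tfrac12\log s+O(1)\,,\quad F'(s)=-\frac1{2s}+O(|\log s|)\,,\quad F''(s)=O(s^{-2})\quad\text{as }s\to0\,,
\]
and $F^{(k)}(s)=O(s^{-3/2-k})$ as $s\to\infty$. Let $g(x)=\log_+(1/|x|)$. Differentiating $S$ we obtain, for $x,y\in\mc S$,
\begin{gather}
\label{S}
0\le S(x,y)=\frac{\sqrt{x_2y_2}}{2\pi}\,g(x-y)+O(1)\,,\\
\label{dS}
\nabla_xS(x,y)=-\frac{\sqrt{x_2y_2}}{2\pi}\frac{x-y}{|x-y|^2}+\frac{g(x-y)}{4\pi}\,e_2+O(1)\,,\\
\label{H}
H(x,y)=K(x-y)+\frac{g(x-y)}{4\pi x_2}\,e_1+O(1)\,,\\
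\label{Hb}
|\nabla_xS|+|H|\le\frac{C}{|x-y|\,(1+|x-y|)}\,,\qquad|\nabla_xH|+|\nabla_yH|\le\frac{C}{|x-y|^2}\,.
\end{gather}
To quantify concentration we use the function
\[
\Gamma(x)=\min\{\ell,\log_+(|x|/\eps)\}\,.
\]

\begin{definition}
\label{def}
The solution is \emph{separated} at time $t$ if, for every $J$, the support of $\omega_J(\cdot,t)$ lies within distance $\eta$ of $\mc T_J$. Given $D\ge1$, it is \emph{$D$-concentrated} around $q_1,\dots,q_N$ if it is separated, $|q_i-q_k|\ge1/\ell$ for $i\ne k$, $\dist(q_i,\mc T_{J(i)})\le\eta/10$, and the \emph{cores} $\nu_i=\omega_{J(i)}\id_{\Sigma(q_i|\sqrt\eps)}$ satisfy
\[
\Big|\int\nu_i-a_i\Big|\le\frac D\ell\,,\qquad\int\!\rmd x\,\Gamma(x-q_i)\,|\nu_i(x)|\le D\,.
\]
The \emph{tail} is $\nu_0=\omega-\sum_{i=1}^N\nu_i$. We also call core the disk $\Sigma(q_i|\sqrt\eps)$.
\end{definition}

A core may contain particles of other rings of its family. Their mass is
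\[
f_i(t)=\int_{\Sigma(q_i|\sqrt\eps)}|\omega_{J(i)}-\omega_i|\,.
\]
If the solution is $D$-concentrated, Chebyshev's inequality gives
\begin{equation}
\label{cheb}
\mc M_i(q_i,R,t)\le\frac{2D}{\log R}+f_i(t)\qquad\forall\,R\in[2,\eps^{-1/2}]\,.
\end{equation}

We compare the cores with the classical model of coaxial filaments of Dyson \cite{Dy}, in which we keep only the leading part of the self-induced speed:
\begin{equation}
\label{dyson}
\dot p_i=\mc V_i(p):=\frac{a_i}{4\pi p_{i,2}}\,e_1+\frac1\ell\sum_{k\ne i}a_kH(p_i,p_k)\,,\qquad p_i(0)=\zeta^i\,.
\end{equation}
We put $d(t)=\min\{\eta,\min_{i\ne k}|p_i(t)-p_k(t)|\}$.

\begin{theorem}
\label{thm:3}
Assume Eq.~\eqref{data}, with centers $\zeta^i$ that may depend on $\eps$. Suppose that the solution of Eq.~\eqref{dyson} exists on $[0,T]$ and that, as $\eps\to0$,
\begin{equation}
\label{hyp}
\max_{i,t}\dist(p_i(t),\mc T_{J(i)})\to0\,,\qquad\ell\min_td(t)\to\infty\,,\qquad\int_0^T\!\frac{\rmd t}{d(t)^2}=O(\ell)\,.
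\end{equation}
Then, for $\eps$ small enough and $t\in[0,T]$, the solution is $C$-concentrated around points $q_i(t)$ such that
\[
|q_i(t)-p_i(t)|\le\frac C\ell\,,\qquad f_i(t)\le\frac C\ell\Big(1+\int_0^T\!\frac{\rmd s}{d(s)}\Big)\,.
\]
\end{theorem}

In the setting of Theorem \ref{thm:1}, we put two rings in the same family when they have the same radius and the same sign. The track $\mc T_J$ is the union over $i\in J$ of the segments $\zeta^i([0,T])$ in case (1), and of the half-lines $\zeta^i([0,\infty))$ in cases (2) and (3). Two rings of equal radius and opposite sign move in opposite directions, so their paths can meet only through a head-on collision. Therefore the tracks are at positive distance from each other, as required.

\begin{lemma}
\label{lem:ode}
Let the centers $\zeta^i$ be fixed and $T<T_*$. For $\eps$ small enough the solution of Eq.~\eqref{dyson} exists on $[0,T]$ and satisfies Eq.~\eqref{hyp}. Moreover,
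\[
|p_i(t)-\zeta^i(t)|\le\frac C\ell\log\frac2{d(t)}\,,\qquad\int_0^T\!\frac{\rmd t}{d(t)}\le C\log\ell\,.
\]
\end{lemma}

\begin{proposition}
\label{prop:long}
In cases {\rm(2)} and {\rm(3)} of Theorem \ref{thm:1}, if $c_0$ is small enough, then for $t\le T_\eps$ the solution is $CW(t)$-concentrated around points satisfying Eq.~\eqref{main2}, and $f_i(t)\le C(W(t)+\Theta_\eps)/\ell$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:1}}
In case (1) we combine Lemma \ref{lem:ode}, Theorem \ref{thm:3}, and Eq.~\eqref{cheb}. Here we use that $d(t)\ge1/\ell$ in general, while $d(t)\ge c$ if there are no overtakings in $[0,T]$. Cases (2) and (3) follow from Proposition \ref{prop:long} and Eq.~\eqref{cheb}. \qed

\subsection{Proof of Theorem \ref{thm:2}}
Along Eq.~\eqref{leap} the quantity $\sum_i|Y_i|^2$ grows at most exponentially, and
\[
\sum_{i<k}\log|Y_i-Y_k|+\frac1{4r_*^2}\sum_iY_{i,2}^2
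\]
is conserved. Hence $Y(t)$ is global and has no collisions. Let $\zeta^*(t)=\zeta^*+a\,t\,e_1/(4\pi r_*)$ and write $p_i(t)=\zeta^*(t)+\ell^{-1/2}Y^\eps_i(t)$. As long as the points $Y^\eps_i$ stay bounded and apart, Eq.~\eqref{H} shows that they solve Eq.~\eqref{leap} up to an error $O(\ell^{-1/2}\log\ell)$. By Gronwall's lemma, $|Y^\eps-Y|\le C\ell^{-1/2}\log\ell$ on $[0,T]$, and so $d(t)\ge c\,\ell^{-1/2}$. Thus Eq.~\eqref{hyp} holds with a single family, whose track is $\zeta^*([0,T])$. Theorem \ref{thm:3} and Eq.~\eqref{cheb} give the result. \qed

\section{Estimates at a fixed time}
\label{sec:3}

In this section the solution is assumed to be separated. Since $\omega/x_2$ is transported, $|\omega|\le C\eps^{-2}$. From the identity $g(x)=\ell-\Gamma(x)+\log_+(\eps/|x|)$ we deduce that
\begin{equation}
\label{gmu}
g*\mu=\ell\|\mu\|-\Gamma*\mu+O(1)\qquad\text{whenever }0\le\mu\le|\omega|\,.
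\end{equation}
Note also that $\Gamma(x+y)\le\Gamma(x)+\Gamma(y)+\log2$. Consequently, if the solution is $D$-concentrated,
\begin{equation}
\label{basic}
\begin{gathered}
\|\nu_0\|\le\frac{ND}\ell\,,\qquad g*|\nu_0|\le CD\,,\qquad g*|\omega|\le C\ell\,,\\
\int\nu_i\,(g*\nu_i)=\ell a_i^2+O(D)\,.
\end{gathered}
\end{equation}
We introduce the energy, the impulse, and a logarithmic moment:
\[
E(\mu)=\iint S(x,y)\mu(x)\mu(y)\,,\qquad P(\mu)=\int x_2^2\,\mu\,,\qquad\mc G(\mu)=\int\mu\,(\Gamma*\mu)\,.
\]
By Eqs.~\eqref{data}, \eqref{S}, and \eqref{gmu}, at time zero $2\pi E(\omega_i)=\ell a_i^2r_i+O(1)$.

\begin{lemma}
\label{lem:static}
If $0\le\mu\le|\omega|$, then
\begin{equation}
\label{static}
2\pi E(\mu)+r_-\,\mc G(\mu)\le\ell\,\|\mu\|\int x_2\,\mu+C\,.
\end{equation}
If moreover $\|\mu\|\ge c$, there is $q\in\supp\mu$ such that $\Gamma*\mu(q)\le C\mc G(\mu)$, and the mass of $\mu$ outside $\Sigma(q|\sqrt\eps)$ is at most $C\mc G(\mu)/\ell$.
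\end{lemma}

\begin{proof}
By Eq.~\eqref{S} and the identity for $g$,
\[
2\pi E(\mu)=\iint\sqrt{x_2y_2}\,\big(\ell-\Gamma(x-y)\big)\mu(x)\mu(y)+O(1)\,,
\]
and $r_-\le\sqrt{x_2y_2}\le(x_2+y_2)/2$. For the second claim, choose $q$ where $\Gamma*\mu$ does not exceed its $\mu$-average, and use that $\Gamma(x)\ge\ell/2$ for $|x|\ge\sqrt\eps$.
\end{proof}

Next we compute the speed of a core. The usual symmetrization gives
\[
\int\mu\,u[\mu]\cdot\nabla\xi=\iint\mc K_\xi(x,y)\mu(x)\mu(y)\,,
\]
where $2\mc K_\xi(x,y)=\nabla\xi(x)\cdot H(x,y)+\nabla\xi(y)\cdot H(y,x)$. Since $K$ is odd, Eq.~\eqref{H} implies, for $0<h\le1$,
\begin{equation}
\label{sym}
|\mc K_\xi(x,y)|\le C\big(h^{-1}+g(x-y)\big)\qquad\text{if }|\nabla\xi|+h|\nabla^2\xi|\le C\,.
\end{equation}

\begin{lemma}
\label{lem:motion}
Let the solution be $D$-concentrated and $i\in J$. Let $\xi\in C^2(\bb R^2)$ satisfy $|\nabla\xi|\le C$ and $|\nabla^2\xi|\le C\ell$. Suppose that $\nabla\xi$ equals a unit vector $e$ on the $i$-th core, and vanishes on the other cores of $J$. Then
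\[
\frac1\ell\int\omega_J\,u\cdot\nabla\xi=a_i\,e\cdot\mc V_i(q)+O(D/\ell)\,.
\]
\end{lemma}

\begin{proof}
The other families induce a bounded velocity on $\supp\omega_J$, and $H(q_i,q_k)$ is bounded for $k\notin J$. It remains to evaluate $\iint\mc K_\xi\,\omega_J\omega_J$. By Eq.~\eqref{sym} with $h=1/\ell$ and Eq.~\eqref{basic}, the pairs with a point in the tail contribute $O(D)$. On the pairs inside the $i$-th core the terms containing $K$ cancel, and Eqs.~\eqref{H} and \eqref{basic} give $\ell a_i^2\,e\cdot e_1/(4\pi q_{i,2})+O(D)$. Since $|q_i-q_k|\ge1/\ell$, by Eq.~\eqref{Hb} the pairs formed by the cores $i$ and $k$ give $a_ia_k\,e\cdot H(q_i,q_k)+O(D)$. On all other pairs $\mc K_\xi=0$.
\end{proof}

\section{Construction of the cuts}
\label{sec:4}

The cuts are level sets of a function $\varphi$ whose level sets near zero avoid the cores.

\begin{assumption}
\label{ass}
The solution is $D$-concentrated at every time of $I=[t_0,t_1]$, the family $J$ is positive, and $1/\ell\le h\le\eta$. We are given
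\[
\varphi(x,t)=\phi(x)-V(t-t_0)\,,\qquad\phi\in C^2(\bb R^2)\,,\quad|\nabla\phi|\le1\,,\quad|\nabla^2\phi|\le C/h\,,
\]
and a set $A\subset J$ such that, for all $t\in I$, we have $\varphi>h$ on the cores with index in $A$, and $\varphi<-h$ on the cores with index in $J\setminus A$.
\end{assumption}

\begin{lemma}
\label{lem:cut}
There is $C_1>0$ such that, under Assumption \ref{ass} with $V\ge C_1D/(h\ell)$, there is a non-decreasing function $\lambda\colon I\to[-h/2,h/2]$ for which the sets $\Omega_t=\{x\colon\varphi(x,t)>\lambda(t)\}$ have the following properties.
\begin{itemize}
\item[(a)] A particle of $\supp\omega_J$ that belongs to $\Omega_t$ at time $t$ belongs to $\Omega_s$ at every earlier time $s\in I$.
\item[(b)] If $\Omega'$ is either $\Omega_t$ or its complement, then
\[
\int_{\Omega'}\!\rmd y\,\frac{\omega_J(y,t)}{|x-y|}\le\frac{CD}h\qquad\forall\,x\notin\Omega'\,.
\]
\end{itemize}
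\end{lemma}

\begin{proof}
Let $\alpha=\sum_{i\in A}a_i$ and $m(\lambda,t)=\int_{\varphi>\lambda}\omega_J$. By assumption, $|m(\lambda,t)-\alpha|\le2ND/\ell$ for $|\lambda|\le h$. We set $\kappa=4ND/(h\ell)$ and
\[
\Phi(\lambda,t)=\int(\varphi-\lambda)_+\,\omega_J+\alpha\lambda-\frac\kappa2\lambda^2\,,\qquad|\lambda|\le h\,.
\]
Let $\mc X(t)$ be the set of maximum points of $\Phi(\cdot,t)$, and let $\lambda(t)$ be any element of $\mc X(t)$. Since $\partial_\lambda\Phi=\alpha-m-\kappa\lambda$ almost everywhere, $\mc X(t)\subset[-h/2,h/2]$.

\smallskip\noindent
\textit{Step 1: the vorticity is sparse near the cut.} Let $\lambda\in\mc X(t)$ and $0<s\le h/2$. The inequality $\Phi(\lambda+s,t)+\Phi(\lambda-s,t)\le2\Phi(\lambda,t)$ reads $\int(s-|\varphi-\lambda|)_+\,\omega_J\le\kappa s^2$. Hence
\begin{equation}
\label{sparse}
\int_{|\varphi-\lambda|\le s}\omega_J\le4\kappa s\qquad\forall\,s\in(0,h/4]\,.
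\end{equation}
In particular the level set $\{\varphi=\lambda\}$ carries no mass. So $\Phi(\cdot,t)$ is differentiable at $\lambda$, and $m(\lambda,t)=\alpha-\kappa\lambda$.

Let $\varphi(x,t)=\lambda$. By Eq.~\eqref{sparse}, the mass of $\omega_J$ in $\Sigma(x|s)$ is at most $4\kappa s$ for $s\le h/4$. We split the plane into $\Sigma(x|\eps^2)$, where we use $\omega_J\le C\eps^{-2}$, at most $C\ell$ dyadic annuli, and the exterior of $\Sigma(x|h/4)$. This gives
\begin{equation}
\label{riesz}
\int\!\rmd y\,\frac{\omega_J(y,t)}{|x-y|}\le C+C\kappa\ell+\frac Ch\le\frac{CD}h\,.
\end{equation}
Now let $x$ be arbitrary, and let $x'$ be a point of $\{\varphi=\lambda\}$ nearest to $x$. If $y$ lies on the other side of this set, then $|x-x'|\le|x-y|$, whence $|x'-y|\le2|x-y|$. Eq.~\eqref{riesz} at $x'$ then proves (b), for every $\lambda\in\mc X(t)$. (If the level set is empty, so is the other side.)

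\smallskip\noindent
\textit{Step 2: the cut is faster than the fluid.} Let $\dot\varphi=\ell^{-1}u\cdot\nabla\phi-V$ be the derivative of $\varphi$ along the particle paths. The other families induce a bounded velocity on $\supp\omega_J$. Therefore, by Eqs.~\eqref{Hb} and \eqref{riesz}, if $C_1$ is large then
\begin{equation}
\label{fast1}
\dot\varphi(x,t)<0\qquad\text{whenever }x\in\supp\omega_J(\cdot,t)\text{ and }\varphi(x,t)\in\mc X(t)\,.
\end{equation}
For $\lambda'<\lambda$, the chain rule along the particle paths shows that $\Phi(\lambda',t)-\Phi(\lambda,t)$ is Lipschitz in $t$, with derivative almost everywhere equal to
\[
Q(\lambda',\lambda,t)=\int_{\lambda'<\varphi\le\lambda}\dot\varphi\,\omega_J\,.
\]
We claim that
\begin{equation}
\label{fast2}
\text{$Q$ is continuous and negative at $(\lambda',\lambda,t)$ if $\lambda',\lambda\in\mc X(t)$ and $\lambda'<\lambda$.}
\end{equation}
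Continuity follows by dominated convergence in Lagrangian variables, since the two level sets carry no mass. Let $\mu$ be the restriction of $\omega_J$ to $\{\lambda'<\varphi\le\lambda\}$. Its mass equals $\kappa(\lambda-\lambda')>0$, and it is part of the tail. Applying (b) to both levels, we get $|u[\omega-\mu]|\le CD/h$ wherever $\mu>0$. By Eqs.~\eqref{sym} and \eqref{basic}, also $|\int\mu\,u[\mu]\cdot\nabla\phi|\le C\|\mu\|(h^{-1}+D)$. Thus $Q\le(CD/(h\ell)-V)\|\mu\|<0$ if $C_1$ is large.

\smallskip\noindent
\textit{Step 3: $\lambda(\cdot)$ is non-decreasing.} Otherwise, by bisection, there are times $s_n<s_n'$ with a common limit $s$ such that $\lambda_n'=\lambda(s_n')<\lambda(s_n)=\lambda_n$. By maximality,
\begin{equation}
\label{topkis}
\Phi(\lambda_n',s_n)-\Phi(\lambda_n,s_n)\le0\le\Phi(\lambda_n',s_n')-\Phi(\lambda_n,s_n')\,,
\end{equation}
so the integral of $Q(\lambda_n',\lambda_n,\cdot)$ over $[s_n,s_n']$ is non-negative. Along a subsequence, $\lambda_n'\to\lambda'$ and $\lambda_n\to\lambda$, and both limits belong to $\mc X(s)$. If $\lambda'<\lambda$, this contradicts Eq.~\eqref{fast2}. If $\lambda'=\lambda$, then Eq.~\eqref{fast1} and the compactness of the support give $Q(\lambda_n',\lambda_n,\cdot)\le0$ on $[s_n,s_n']$ for large $n$. The integral then vanishes, and equality holds throughout Eq.~\eqref{topkis}. Thus $\lambda_n'\in\mc X(s_n)$, and Eq.~\eqref{fast2} at time $s_n$ makes the integral negative, again a contradiction.

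\smallskip\noindent
\textit{Step 4: proof of {\rm(a)}.} Along a particle path, the function $\beta(t)=\varphi(x(t),t)-\lambda(t)$ can only jump downwards. Suppose that $\beta(s)\le0<\beta(t)$ with $s<t$, and let $s_*$ be the supremum of the times in $[s,t]$ at which $\beta\le0$. Then $s_*<t$ and $\beta(s_*)=0$. By Eq.~\eqref{fast1} and Step 3, $\beta$ is negative just after $s_*$, which is absurd.
\end{proof}

As a first application, we show that the separation improves on itself.

\begin{lemma}
\label{lem:conf}
There is $c_1>0$ such that, if the solution is $D$-concentrated on $[0,t_1]$ and $Dt_1\le c_1\ell$, then on this interval $\supp\omega_J$ lies within distance $7\eta/10$ of $\mc T_J$, for every $J$.
\end{lemma}

\begin{proof}
Let $h=\eta/10$, and let $\phi+4h$ be a mollification of $\dist(\cdot,\mc T_J)$ at scale $h$, which differs from this distance by at most $h$. Then $\phi<-h$ on the cores of $J$ and on the initial support of $\omega_J$. We apply Lemma \ref{lem:cut} with $A=\emptyset$ and $V=C_1D/(h\ell)$, so that $Vt_1\le h$ for $c_1=h^2/C_1$. By (a), the support never meets $\Omega_t$. Hence $\phi\le2h$ on it.
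\end{proof}

The second application is the balance of energy and impulse on one side of a cut.

\begin{lemma}
\label{lem:bal}
In the setting of Lemma \ref{lem:cut}, assume also that $D\le h\ell$ and $|q_i-q_k|\ge h$ for $i\ne k$. Let $\mu_t=\omega_J\id_{\Omega_t}$ and
\[
U_i=\sum_{k\notin A}a_kH_2(q_i,q_k)\,,\qquad\delta=\min_{i\in A,\,k\notin A}|q_i-q_k|\,,
\]
where $k$ runs over the indices of all the families. Then $\|\mu_t\|$ is non-increasing and, for $t\in I$,
\begin{align*}
2\pi\big[E(\mu_t)-E(\mu_{t_0})\big]&=\int_{t_0}^t\!\rmd s\,\mc Q_E(s)-L_E\,,\\
\ell\big[P(\mu_t)-P(\mu_{t_0})\big]&=\int_{t_0}^t\!\rmd s\,\mc Q_P(s)-L_P\,.
\end{align*}
The losses $L_E,L_P$ are non-negative and vanish if no particle leaves $\Omega$. Moreover, $L_E\le CD^2\log(2/h)/\ell$ and
\begin{align}
\label{QE}
\mc Q_E&=\sum_{i\in A}a_i^2U_i+O\Big(\frac1{\ell\delta^2}+\frac{D^2\log(2/h)}{\ell h}\Big)\,,\\
\label{QP}
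\mc Q_P&=2\sum_{i\in A}a_iq_{i,2}U_i+O\Big(\frac{D^2}{\ell h}\Big)\,.
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cut}(a), a particle starting in $\Omega_{t_0}$ stays in $\Omega_s$ up to an exit time and never returns. So $\|\mu_t\|$ is non-increasing, and the total mass that leaves is at most $CD/\ell$.

For each pair of particles starting in $\Omega_{t_0}$, we integrate the derivative of $S(x(s),y(s))$ up to time $t$, or up to the first exit if this comes earlier. We treat $x_2(s)^2$ in the same way. Integrating over the particles gives the two identities, with
\[
\mc Q_E=\frac{2\pi}\ell\iint\big[u(x)\cdot\nabla_xS+u(y)\cdot\nabla_yS\big]\mu(x)\mu(y)\,,\qquad\mc Q_P=2\int x_2u_2\,\mu\,.
\]
The losses collect the values at the exit times. Since $S\ge0$, the loss $L_E$ is at most $4\pi$ times the mass that leaves, times the largest value of $\psi_J=\int S(\cdot,y)\omega_J(y)$ at an exit point. At such a point $|\varphi|\le h/2$, so the cores of $J$ are at distance at least $h/2$. By Eqs.~\eqref{S} and \eqref{basic}, $\psi_J\le C(D+\log(2/h))$ there. This proves the bound on $L_E$.

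The field $u[\mu]$ is orthogonal to the gradient of $\int S(\cdot,y)\mu(y)$, and $\partial_{x_1}S$ is antisymmetric. Hence, in both $\mc Q_E$ and $\mc Q_P$, we may replace $u$ by $\tilde u=u[\tilde\mu]$, where $\tilde\mu=\omega-\mu$. By Lemma \ref{lem:cut}(b) and the separation, $|\tilde u|\le CD/h$ wherever $\mu>0$. A core with index in $A$ is at distance at least $h/2$ from $\supp\tilde\mu$, so that by Eq.~\eqref{Hb},
\begin{equation}
\label{ucore}
\tilde u_2=U_i+O\Big(\frac D{\ell h}\Big)\quad\text{on the $i$-th core,}\qquad|U_i|\le\frac Ch\,.
\end{equation}
Splitting $\mu$ into cores and tail, we obtain Eq.~\eqref{QP}.

By Eq.~\eqref{dS}, $(\nabla_x+\nabla_y)S=g(x-y)e_2/(2\pi)+O(1)$. Therefore
\begin{equation}
\label{split}
\ell\mc Q_E=\int\tilde u_2\,(g*\mu)\,\mu+2\pi\iint\big(\tilde u(x)-\tilde u(y)\big)\cdot\nabla_xS\,\mu(x)\mu(y)+O(D/h)\,.
\end{equation}
In the first integral the tail contributes $O(D^2/h)$, by Eq.~\eqref{basic}. For $i\in A$ we have $\int\nu_i\,(g*\mu)=\ell a_i^2+O(D+\log(2/h))$. Together with Eq.~\eqref{ucore}, this shows that the first integral equals $\ell\sum_{i\in A}a_i^2U_i+O(D^2h^{-1}\log(2/h))$.

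For the second integral we use
\[
|H(x,w)-H(y,w)|\le\frac{C|x-y|}{|x-w|\,|y-w|}\qquad\forall\,x,y,w\in\mc S\,.
\]
To check this, suppose that $|x-w|\le|y-w|$, and apply the second bound in Eq.~\eqref{Hb} if $2|x-y|\le|y-w|$, and the first one otherwise. The second integral in Eq.~\eqref{split} is thus bounded by
\[
C\int\!\rmd w\,|\tilde\mu(w)|\,\mc I(w)^2\,,\qquad\mc I(w)=\int\!\rmd x\,\frac{\mu(x)}{|x-w|}\,.
\]
By Lemma \ref{lem:cut}(b) and the separation, $\mc I\le CD/h$ wherever $\tilde\mu\ne0$. So the tail contributes at most $CD^3/(\ell h^2)\le CD^2/h$. A core with index outside $A$ is at distance at least $h/2$ from $\supp\mu$, and there $\mc I\le C/\delta+CD/(\ell h)$. This proves Eq.~\eqref{QE}.
\end{proof}

\section{Analysis of the motion for bounded times}
\label{sec:5}

In this section we prove Theorem \ref{thm:3}. Let $\rho=\min_td(t)/100$, so that $\ell\rho\to\infty$. We fix a smooth function $\chi\colon\bb R^2\to[0,1]$, equal to one on $\Sigma(0|1)$ and supported in $\Sigma(0|2)$, and define
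\begin{gather*}
\chi_i(x,t)=\chi\Big(\frac{x-p_i(t)}\rho\Big)\,,\qquad\sigma_i=\chi_i\,|\omega_{J(i)}|\,,\qquad b_i=\int(x-p_i)\,\sigma_i\,,\\
\Delta_i=2\pi E(\sigma_i)-\ell a_i^2p_{i,2}\,,\qquad Z(t)=1+\sum_i\big(|\Delta_i(t)|+\ell|b_i(t)|\big)\,.
\end{gather*}
The function $Z$ is continuous, and $Z(0)\le C$. Given a constant $Z_*>Z(0)$, let $t_1\le T$ be the largest time such that the solution is separated and $Z\le Z_*$ on $[0,t_1]$. We work on this interval. The constants $C$ will not depend on $Z_*$, although the required smallness of $\eps$ will. We put $\beta(t)=1+1/(\ell d(t)^2)$, whose integral over $[0,T]$ is bounded by Eq.~\eqref{hyp}.

\smallskip\noindent
\textit{Step 1: concentration.} Let $m_i=\|\sigma_i\|$. Since $\int x_2\sigma_i=m_ip_{i,2}+b_{i,2}$, Eq.~\eqref{static} gives
\[
\ell\,p_{i,2}\,(a_i^2-m_i^2)+r_-\,\mc G(\sigma_i)\le CZ\,.
\]
Hence $m_i\ge|a_i|-CZ/\ell$ for every $i$. The functions $\chi_i$ have disjoint supports, so $\sum_im_i\le\sum_i|a_i|$. It follows that $m_i=|a_i|+O(Z/\ell)$, and then $\mc G(\sigma_i)\le CZ$. Let $q_i$ be the point given by Lemma \ref{lem:static} for $\sigma_i$. Then $b_i=m_i(q_i-p_i)+O(\sqrt\eps+\rho Z/\ell)$, whence
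\begin{equation}
\label{qp}
|q_i-p_i|\le CZ/\ell\le\rho/4\,.
\end{equation}
In particular $\chi_i=1$ on $\Sigma(q_i|\sqrt\eps)$, and the solution is $CZ(t)$-concentrated around the points $q_i(t)$.

\smallskip\noindent
\textit{Step 2: positions.} From now on we suppose that $J=J(i)$ is positive. Since $\ell d\ge1$, there is a constant $V\ge1$ with $|\dot p_k|\le V$ for all $k$. We use Eq.~\eqref{weak} and Lemma \ref{lem:motion} with $\xi=e\cdot(x-p_i)\chi_i$, for $e=e_1,e_2$. This gives
\[
\dot b_i=a_i\big[\mc V_i(q)-\mc V_i(p)\big]+O(Z/\ell)\,.
\]
By Eqs.~\eqref{Hb} and \eqref{qp},
\begin{equation}
\label{bdot}
\ell\,|\dot b_i|\le C\beta Z\,.
\end{equation}

\smallskip\noindent
\textit{Step 3: energies.} We divide $[0,t_1]$ by the times
\[
s_0=0\,,\qquad s_{n+1}=\min\{t_1,\,s_n+h_n/V\}\,,\qquad h_n=d(s_n)/10\,.
\]
On $[s_n,s_{n+1}]$ each $p_k$ moves by at most $h_n$, and $8h_n\le d\le12h_n$. So the number $n_*$ of intervals satisfies
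\begin{equation}
\label{steps}
n_*\le1+C\int_0^T\!\frac{\rmd t}{d(t)}\le C\sqrt\ell\,.
\end{equation}
On the $n$-th interval we take $h=h_n$ and
\[
\varphi(x,t)=5h-\sqrt{|x-p_i(s_n)|^2+h^2}-V(t-s_n)\,.
\]
We have $\varphi>h$ on $\Sigma(p_i(s_n)|2h)$, which contains $\supp\chi_i$. We have $\varphi<-h$ outside $\Sigma(p_i(s_n)|6h)$, and so on $\supp\chi_k$ for $k\ne i$. Since $\ell h\to\infty$, Lemmas \ref{lem:cut} and \ref{lem:bal} apply with $A=\{i\}$ and $D=CZ_*$.

The difference $\mu_t-\sigma_i$ is non-negative, is part of the tail, and is supported at distance at least $\rho/2$ from all the cores. By Eqs.~\eqref{S} and \eqref{basic},
\[
0\le E(\mu_t)-E(\sigma_i)\le CD(D+\log\ell)/\ell\,.
\]
Moreover $\delta\ge d/2$, and Eqs.~\eqref{dyson}, \eqref{Hb}, and \eqref{qp} give $U_i=\ell\dot p_{i,2}+O(Z/(\ell d^2))$. The main term in Eq.~\eqref{QE} therefore cancels against the derivative of $\ell a_i^2p_{i,2}$, and for $t\in[s_n,s_{n+1}]$ we find
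\[
|\Delta_i(t)-\Delta_i(s_n)|\le C\int_{s_n}^t\!\rmd s\,\beta Z+CZ_*^2\,\frac{\log\ell}\ell\,.
\]

\smallskip\noindent
\textit{Step 4: conclusion.} Summing over the intervals and using Eqs.~\eqref{bdot} and \eqref{steps}, we obtain
\[
Z(t)\le C+C\int_0^t\!\rmd s\,\beta Z+CZ_*^2\,\frac{\log\ell}{\sqrt\ell}\,.
\]
For $\eps$ small the last term is less than one. Gronwall's lemma gives $Z\le C_2$ on $[0,t_1]$, with $C_2$ independent of $Z_*$. We choose $Z_*=2C_2$. By Lemma \ref{lem:conf}, the separation also holds with room to spare on $[0,t_1]$. By continuity $t_1=T$, and Step 1 gives the concentration and the bound on $|q_i-p_i|$.

It remains to estimate $f_i$. By Lemma \ref{lem:cut}(a), the particles in the $i$-th core at time $t\in[s_n,s_{n+1}]$ were in $\Omega_{s_n}$ at time $s_n$. At that time they belonged either to the $i$-th core or to the tail. Thus $f_i(t)\le f_i(s_n)+C/\ell$. Since $f_i(0)=0$, the first bound in Eq.~\eqref{steps} completes the proof. \qed

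\section{Analysis of the motion for long times}
\label{sec:6}

In this section we prove Proposition \ref{prop:long}. Gronwall's lemma is no longer sufficient. We use instead that mass and impulse can only pass from a ring to the rings behind it.

We fix $T_0\ge1$ larger than all the overtaking times, and $h\in(0,\eta/20]$ such that $|\zeta^i(t)-\zeta^k(t)|\ge10h$ for $t\ge T_0$ and $i\ne k$. On $[0,T_0]$ the statement follows from Theorem \ref{thm:3} and Lemma \ref{lem:ode}. At time $T_0$ these results also give $C$-concentration with
\begin{equation}
\label{start}
|q_i(T_0)-\zeta^i(T_0)|\le C/\ell\,,\qquad f_i(T_0)\le C\Theta_\eps/\ell\,.
\end{equation}

We fix $\tau\in[T_0,T_\eps]$ and write $W=W(\tau)$. In both cases (2) and (3), if $c_0\le1$,
\begin{equation}
\label{W}
\tau W\le2c_0\ell\,,\qquad\int_{T_0}^\tau\!\rmd t\,\max_{i\ne k}\frac1{|\zeta^i(t)-\zeta^k(t)|^2}\le CW\,.
\end{equation}
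Let $D=D_*W$, with $D_*$ a large constant. Let $t_1\le\tau$ be the largest time such that, at each $t\in[T_0,t_1]$, the solution is $D$-concentrated around some points with $|q_i-\zeta^i(t)|\le h$. This condition is closed, by the continuity of $\omega$ in $L^1$. The constants $C$ below do not depend on $D_*$ or $c_0$. We take $c_0$ small depending on $D_*$. Then $D/\ell$ is as small as we wish, and
\begin{equation}
\label{small}
D^2\tau/\ell\le W\,,\qquad D\tau\le c_1\ell\,.
\end{equation}

\smallskip\noindent
\textit{Step 1: one-sided balances.} Let $J$ be a positive family of radius $r$. We label its rings $1,\dots,n$ so that $\zeta^1_1(t)<\dots<\zeta^n_1(t)$ for $t\ge T_0$. For each $j\le n$, Lemmas \ref{lem:cut} and \ref{lem:bal} apply on $[T_0,t_1]$ with
\[
\varphi(x,t)=x_1-\zeta^j_1(t)+5h\,,\qquad V=v_j>0\,,\qquad A=\{j,\dots,n\}\,.
\]
They provide half-planes $\Omega^1_t\supset\dots\supset\Omega^n_t$. We set $\mu^j=\omega_J\id_{\Omega^j_t}$ and $\mu^{n+1}=0$. The mass, impulse, and energy of $\mu^j$ at time $T_0$ are computed from Eqs.~\eqref{S}, \eqref{basic}, and \eqref{start}. By Eqs.~\eqref{Hb} and \eqref{W}, the time integrals of $|U_i|$ and $\delta^{-2}$ are at most $CW$. By Eq.~\eqref{small}, so is the total contribution of the other errors in Lemma \ref{lem:bal}. Therefore, on $[T_0,t_1]$,
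\begin{gather}
\label{oneside}
\|\mu^j\|\le\sum_{i=j}^na_i+\frac{CW}\ell\,,\qquad\frac{P(\mu^j)}{r^2}\le\sum_{i=j}^na_i+\frac{CW}\ell\,,\\
\label{Ej}
2\pi E(\mu^j)=\ell\,r\sum_{i=j}^na_i^2+O(W)\,.
\end{gather}

\smallskip\noindent
\textit{Step 2: improved concentration.} Let $\sigma_j=\mu^j-\mu^{j+1}$. Consider the mutual energy of $\sigma_j$ and $\mu^{j+1}$. The pairs with a point in a core are at distance at least $h/2$, and contribute $O(1)$. The pairs in the tail contribute $O(D^2/\ell)$. Hence Eq.~\eqref{Ej} yields $2\pi E(\sigma_j)=\ell ra_j^2+O(W)$. We put
\[
m_j=\|\sigma_j\|\,,\qquad P_j=P(\sigma_j)/r^2\,,\qquad n_j=\tfrac34m_j+\tfrac14P_j\,.
\]
By the Cauchy--Schwarz and Young inequalities, $m_j\int x_2\sigma_j\le r\,m_j^{3/2}P_j^{1/2}\le r\,n_j^2$. Then Eq.~\eqref{static} gives
\begin{equation}
\label{nj}
\ell\,r\,(a_j^2-n_j^2)+r_-\,\mc G(\sigma_j)\le CW\,,
\end{equation}
and so $n_j\ge a_j-CW/\ell$. Thus a fixed convex combination of the left-hand sides in Eq.~\eqref{oneside} is at least $\sum_{i\ge j}a_i-CW/\ell$. It follows that both inequalities in Eq.~\eqref{oneside} are equalities up to $O(W/\ell)$. Taking differences in $j$ and returning to Eq.~\eqref{nj}, we get
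\begin{equation}
\label{rigid}
m_j=a_j+O(W/\ell)\,,\qquad P_j=a_j+O(W/\ell)\,,\qquad\mc G(\sigma_j)\le CW\,.
\end{equation}

Let $q_j'$ be the point given by Lemma \ref{lem:static} for $\sigma_j$. The disks $\Sigma(q_j|\sqrt\eps)$ and $\Sigma(q_j'|\sqrt\eps)$ both carry more than half of the mass of $\sigma_j$. So $|q_j'-q_j|\le2\sqrt\eps$, and $\sigma_j=\omega_J$ on the second disk. Doing this for every family, we conclude that the solution is $CW$-concentrated around the points $q_j'$. The estimate on $P_j$ also gives
\begin{equation}
\label{rad}
|q_{j,2}'-r|\le CW/\ell\,.
\end{equation}

\smallskip\noindent
\textit{Step 3: axial motion.} Let $\xi\in C_c^\infty(-3h,3h)$ with $\xi(s)=s$ for $|s|\le2h$, and define
\begin{equation}
\label{b}
b(t)=\int\xi\big(x_1-\zeta^j_1(t)\big)\,\omega_J=a_j\big(q_{j,1}'-\zeta^j_1(t)\big)+O(W/\ell)\,.
\end{equation}
By Eq.~\eqref{weak}, Lemma \ref{lem:motion}, and Eq.~\eqref{rad},
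\begin{equation}
\label{bd}
\dot b=a_j\Big(\frac{a_j}{4\pi q_{j,2}'}-v_j\Big)+O(W/\ell)=O(W/\ell)\,.
\end{equation}
With Eq.~\eqref{start}, this gives $|q_j'-\zeta^j(t)|\le C\tau W/\ell$ on $[T_0,t_1]$.

\smallskip\noindent
\textit{Step 4: conclusion.} We choose $D_*$ larger than twice the concentration constants found on $[0,T_0]$ and in Step 2. We then take $c_0$ so small that $|q_j'-\zeta^j(t)|\le h/2$. By Eq.~\eqref{small}, Lemma \ref{lem:conf} applies on $[0,t_1]$. All the conditions defining $t_1$ therefore hold at time $t_1$ with room to spare, and by continuity $t_1=\tau$. This proves the concentration and Eq.~\eqref{main2} at time $\tau$.

Finally, a particle in the $j$-th core at time $\tau$ was in $\Omega^j_{T_0}$ at time $T_0$. If it was also in $\Omega^{j+1}_{T_0}$, then it has left $\Omega^{j+1}$. The mass of such particles is at most $\|\mu^{j+1}(T_0)\|-\|\mu^{j+1}(\tau)\|\le CW/\ell$, by Eq.~\eqref{rigid}. The remaining particles were in the $j$-th core or in the tail at time $T_0$. Hence $f_j(\tau)\le f_j(T_0)+CW/\ell$, and Eq.~\eqref{start} completes the proof. \qed

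\appendix

\section{Proof of Lemma \ref{lem:ode}}
\label{app:a}

We write $i\sim k$ if the rings $i$ and $k$ have an overtaking in $[0,T]$. In this case $r_i=r_k$, $a_ia_k>0$, and $a_i\ne a_k$. For all other pairs, $|\zeta^i(t)-\zeta^k(t)|\ge c$ on $[0,T]$. Given a large constant $\Lambda$, let $t_1\le T$ be the largest time such that
\[
|p_i(t)-\zeta^i(t)|\le\ell^{-1/2}\quad\forall\,i\,,\qquad d(t)\ge\Lambda/\ell\,,\qquad\text{for all }t\in[0,t_1]\,.
\]

\smallskip\noindent
\textit{Step 1: the displacements.} Let $i\sim k$ and $w=p_i-p_k$. Then $\dot w=(v_i-v_k)e_1+O(\ell^{-1/2}+\Lambda^{-1})$. So, for $\Lambda$ large, $w_1$ is monotone with $|\dot w_1|\ge c$. Since $|w|\ge\max\{|w_1|,\Lambda/\ell\}$, we deduce that
\begin{equation}
\label{ints}
\int_0^{t_1}\!\frac{\rmd t}{d^2}\le C\ell\,,\qquad\int_0^{t_1}\!\frac{\rmd t}d\le C\log\ell\,,\qquad\int_0^{t_1}\!\rmd t\,\log\frac2d\le C\,.
\end{equation}
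In particular $|p_{i,2}-r_i|\le C\log\ell/\ell$ for all $i$, and so
\[
\dot w=(v_i-v_k)e_1+O\Big(\frac{\log\ell}\ell+\frac1{\ell d}\Big)\,.
\]
We regard $w$ as a complex number. By Eq.~\eqref{ints},
\[
(v_i-v_k)\int_0^t\!\frac{\rmd s}{w(s)}=\int_0^t\!\rmd s\,\frac{\dot w(s)}{w(s)}+O(1)=\log|w(t)|+O(1)\,.
\]
Here we used that the argument of $w$ changes by at most $2\pi$, because $w_1$ vanishes at most once. Now $2\pi K(w)=(\mathrm{Im}\,w^{-1},\mathrm{Re}\,w^{-1})$. Hence the radial component of Eq.~\eqref{dyson}, together with Eq.~\eqref{H}, gives
\begin{equation}
\label{radial}
\ell\,(p_{i,2}-r_i)=2r_i\sum_{k\sim i}\frac{a_k}{a_k-a_i}\log\frac1{|p_i-p_k|}+O(1)\,.
\end{equation}
By Eq.~\eqref{ints}, the time integral of $|p_{i,2}-r_i|$ is then $O(1/\ell)$. The primitive of $K_1(w)$ is bounded, so the axial component gives
\begin{equation}
\label{axial}
|p_{i,1}-\zeta^i_1(t)|\le C/\ell\,.
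\end{equation}
These are the claimed estimates on $[0,t_1]$, and they improve the first condition defining $t_1$. To finish, it suffices to show that, for each large $\Lambda$, we have $d(t_1)>\Lambda/\ell$ when $\eps$ is small. Indeed, then $t_1=T$ and $\ell\min d\to\infty$.

\smallskip\noindent
\textit{Step 2: the minimal distance.} Suppose that $|p_{i_0}-p_{k_0}|=\Lambda/\ell$ at time $t_1$, for a fixed pair along a sequence $\eps\to0$. From now on everything is evaluated at $t_1$, and the constants may depend on $\Lambda$. We have $i_0\sim k_0$, and by Eq.~\eqref{axial} the time $t_1$ is within $C/\ell$ of their overtaking time.

Let $I_0$ be the set of all the rings that meet at this overtaking. They have a common radius $r$, and distinct intensities of the same sign. The other rings are at distance at least $c$ from them. Put $y_i=\ell(p_{i,2}-r)/(2r)$. For distinct $i,k\in I_0$ we have $|p_{i,1}-p_{k,1}|\le C/\ell$ and $|p_i-p_k|\ge\Lambda/\ell$. So $\ell|p_i-p_k|$ is comparable to $1+|y_i-y_k|$, and $y_{i_0}-y_{k_0}$ is bounded. Eq.~\eqref{radial} becomes the case $n=0$, $L_0=\ell$, $B_0=0$ of the relation
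\begin{equation}
\label{ind}
y_i=B_n+\sum_{k\in I_n\setminus\{i\}}\frac{a_k}{a_k-a_i}\log\frac{L_n}{1+|y_i-y_k|}+O(1)\qquad\forall\,i\in I_n\,,
\end{equation}
where $L_n\to\infty$, the number $B_n$ does not depend on $i$, and $i_0,k_0\in I_n$.

We show that Eq.~\eqref{ind} for $I_n$ implies the same relation for a proper subset $I_{n+1}$. Let $L_{n+1}=\log L_n$. The largest difference $\bar y$ of the $y_i$ in $I_n$ satisfies $\bar y\le CL_{n+1}+C\log(1+\bar y)$, so $\bar y\le CL_{n+1}$. Inserting this in Eq.~\eqref{ind}, we get
\[
y_i=B_n+\gamma_iL_{n+1}+O(\log L_{n+1})\,,\qquad\gamma_i=\sum_{k\in I_n\setminus\{i\}}\frac{a_k}{a_k-a_i}\,.
\]
Let $I_{n+1}=\{i\in I_n\colon\gamma_i=\gamma_{i_0}\}$. This set contains $k_0$, because $y_{i_0}-y_{k_0}$ is bounded. It is a proper subset of $I_n$, because $\gamma_i>0$ for the smallest $|a_i|$ and $\gamma_i<0$ for the largest. If $i\in I_{n+1}$ and $k\in I_n\setminus I_{n+1}$, then $1+|y_i-y_k|$ is comparable to $L_{n+1}$. Writing $L_n=(L_n/L_{n+1})L_{n+1}$ in Eq.~\eqref{ind}, we obtain the relation for $I_{n+1}$, with $B_{n+1}=B_n+\gamma_{i_0}\log(L_n/L_{n+1})$.

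We have produced an infinite strictly decreasing sequence of finite sets, which is impossible. \qed

\section{Proof of Proposition \ref{prop:sharp}}
\label{app:b}

(a) Take $N=2$, $r_1=r_2$, $z_1=-z_2<0$, $a_1=-a_2>0$, and an initial vorticity that is odd in $x_1$. By uniqueness it stays odd, so the line $x_1=0$ is invariant and $\omega_1$ remains supported in $\{x_1<0\}$. On the other hand, $\zeta^1_1(t)>0$ for $t>T_*$.

\smallskip
(b) Take $N=1$, $a_1=1$, a constant $B>1$, and $\eps'=\eps/B$. Let $\omega(\cdot,0)$ be constant on $\Sigma(\zeta^1|\eps'/2)$, zero elsewhere, and of mass one. This datum satisfies Eq.~\eqref{data} with $M=4B^2/\pi$. It also satisfies it with $\eps'$ in place of $\eps$ and $M=4/\pi$. In the second description, $\ell$ is replaced by $\ell'=\ell+\log B$, and the time by $t'=t\ell'/\ell$. Case (2) of Theorem \ref{thm:1} then gives, for $1\le t\le c\,\ell$,
\[
|q_1-\zeta^1-v_1t'e_1|\le C(1+t')/\ell'+2\sqrt\eps\le3Ct/\ell\,,
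\]
with $C$ independent of $B$. Hence $|q_1-\zeta^1(t)|\ge(v_1\log B-3C)\,t/\ell$, and it suffices to take $B$ large.

\smallskip
(c) Take two positive rings with $r_1\ne r_2$, $v_1=v_2$, and $z_1\ne z_2$. Each forms a family. Since $F'<0$, the number $U=a_2H_2(\zeta^1,\zeta^2)$ is not zero. Let $\tau=\vartheta\sqrt\ell$, with $\vartheta\le c_0$ small. The constants below do not depend on $\vartheta$.

By Proposition \ref{prop:long}, on $[0,\tau]$ the solution is $C\tau$-concentrated around points with $|q_i-\zeta^i(t)|\le C\vartheta^2$. We apply Lemma \ref{lem:bal} to $J=A=\{1\}$, with $h=\eta$ and $\phi$ a large constant. Then $\Omega_t=\bb R^2$ and there are no losses. We find $\mc Q_E=a_1^2U+O(\vartheta^2)$ and $\mc Q_P=2a_1r_1U+O(\vartheta^2)$. With $\bar r(t)=r_1+Ut/\ell$, this gives
\[
2\pi E(\omega_1)=\ell a_1^2\bar r+O(\vartheta^2\tau)\,,\qquad P(\omega_1)=a_1\bar r^2+O(\vartheta^2\tau/\ell)\,.
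\]
Since $\int x_2\omega_1\le\sqrt{a_1P(\omega_1)}$, Lemma \ref{lem:static} yields $\mc G(\omega_1)\le C\vartheta^2\tau$. The same argument applies to the second ring. So the solution is in fact $C\vartheta^2\tau$-concentrated, with $q_{1,2}=\bar r+O(\vartheta^2\tau/\ell)$. We define $b$ as in Eq.~\eqref{b}. The first equality in Eq.~\eqref{bd}, with $\vartheta^2\tau$ in place of $W$, becomes
\[
\dot b=-\frac{a_1v_1U}{r_1}\,\frac t\ell+O(\vartheta^2\tau/\ell)\,.
\]
Integrating over $[0,\tau]$, we obtain
\[
q_{1,1}(\tau)-\zeta^1_1(\tau)=-\frac{v_1U}{2r_1}\,\vartheta^2+O(\vartheta^4)+o(1)\qquad\text{as }\eps\to0\,,
\]
which stays away from zero if $\vartheta$ is small. \qed

\end{document}
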